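\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb,hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\qp}{\Q_p}
\newcommand{\bG}{\mathbb G}
\newcommand{\bB}{\mathbb B}
\newcommand{\bT}{\mathbb T}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bV}{\mathbb V}
\newcommand{\bW}{\mathbb W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sH}{\mathsf H}
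\newcommand{\sE}{\mathsf E}
\newcommand{\rD}{\mathrm D}
\newcommand{\one}{\mathbf 1}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\crs}{\mathrm{cr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Cs}{\cC^{\mathrm{soc}}}
\newcommand{\Dc}{\rD^b_{\mathrm{coh}}}
\newcommand{\ul}{\underline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\PS}{PS}
\DeclareMathOperator{\real}{real}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
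\newtheorem{prop}[equation]{Proposition}
\newtheorem{lm}[equation]{Lemma}
\newtheorem{coroll}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\newtheorem{rk}[equation]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The finite slope block for $\GL_n$]{The finite slope block for $\GL_n$\\ and the stack of $(\varphi,\Gamma)$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A generic crystabelline parameter with regular weights gives rise to finitely many locally analytic principal series of $\GL_n(L)$, where $L$ is any $p$-adic field. We embed the derived category that they generate, fully faithfully and exactly, into coherent sheaves on the stack of $(\varphi,\Gamma)$-modules completed along the crystabelline locus. The supports of the resulting sheaves recover the locally analytic socle. The main step, which needs no genericity, describes the category generated by principal series in terms of an explicit Hecke algebra. It uses Frobenius weights supplied by the Hyodo--Kato stack of the flag variety.
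\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hecke eigenspaces of $p$-adic automorphic forms on definite unitary groups should realise a $p$-adic local Langlands correspondence for $G=\GL_n(L)$, with $L/\qp$ finite. At a crystalline point, the pieces of such an eigenspace that have been written down are built from locally analytic principal series. They are the socle constituents of \cite{BHS}, the ``finite slope'' representation of Breuil and Herzig \cite{BH}, and the representations of Ding \cite{Ding} and Breuil--Ding \cite{BD}, which detect the Hodge filtration.

Each of these is one object, constructed by hand, of a category that does not depend on the Hodge filtration. The programme of Emerton, Gee and Hellmann predicts that this whole category has a Galois-theoretic meaning. There should be a functor from locally analytic representations to coherent sheaves on the stack of $(\varphi,\Gamma)$-modules over the Robba ring, fully faithful on a suitable class of representations (see \cite[Conj.~6.2.4]{EGH} and the discussion around it). In this article we determine the category, with all its higher extensions, and construct such an embedding for every $n$ and every $L$.\\

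Take a finite extension $E$ of $\qp$ into which $L$ has $d:=[L:\qp]$ embeddings. For each embedding $\sigma$ fix integers $h_{1,\sigma}<\dots<h_{n,\sigma}$. Fix also smooth characters $\chi_1,\dots,\chi_n:L^\times\to E^\times$ satisfying the genericity condition of \cite{BH}:
\begin{equation}\label{eq:generic}
\chi_i\chi_j^{-1}\notin\{1,|\cdot|_L^{\pm1}\}\qquad(i\ne j).
\end{equation}
A permutation $w\in S_n^d$ of the weights and a refinement $u\in S_n$ give a principal series $\PS(w,u)$, with irreducible socle $C(w,u)$ (see \S\ref{sec:block}). Write $\rD(G)$ for the derived $\infty$-category of solid locally $\qp$-analytic representations of $G$ over $E$ \cite{RJRC}. We define two subcategories.
\begin{itemize}
\item $\cC$ consists of the representations having a finite filtration with quotients among the $C(w,u)$. It contains all the representations mentioned above.
\item $\cD\subseteq\rD(G)$ consists of the bounded complexes with cohomology in $\cC$. We call it the \emph{finite slope block}.
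\end{itemize}
Neither the central nor the infinitesimal character is required to act by scalars.

On the Galois side, let $\fX^\crs$ be the stack of crystabelline $(\varphi,\Gamma)$-modules with Weil--Deligne representation $\oplus_i\chi_i$ and Hodge filtration jumping at the $h_{i,\sigma}$. Let $\wh\fX$ be the formal completion along $\fX^\crs$ of the stack of all $(\varphi,\Gamma)$-modules of rank $n$. The Hodge filtration of $D\in\fX^\crs(E)$ singles out a subset $\Cs(D)$ of the $C(w,u)$, its ``locally analytic socle'' \cite[\S5.1]{BH}.

\begin{thm}[see \S\ref{sec:proof}]\label{thm:main}
There is a fully faithful $E$-linear exact functor of stable $\infty$-categories
\[\fA:\cD\longrightarrow\Dc(\wh\fX)\]
with the following properties.
\begin{enumerate}
\item For $\pi\in\cC$ the complex $\fA(\pi)$ is a Cohen--Macaulay sheaf in degree $0$. Hence $\fA$ is exact on $\cC$, and
\[\Ext^i_G(\pi,\pi')\xrightarrow{\ \sim\ }\Ext^i_{\wh\fX}(\fA(\pi),\fA(\pi'))\qquad(\pi,\pi'\in\cC,\ i\ge0).\]
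\item The locally algebraic representation $C(1,u)$ is sent to a line bundle on $\fX^\crs$.
\item A point $D\in\fX^\crs(E)$ lies in the support of $\fA(C(w,u))$ if and only if $C(w,u)\in\Cs(D)$.
\end{enumerate}
\end{thm}

All $n!$ refinements and all Hodge filtrations, critical or not, are treated at once. By (iii) and \cite[Thm.~1.3]{BHS}, in the crystalline case and under Taylor--Wiles hypotheses, the supports of these sheaves decide which $C(w,u)$ embed in a given Hecke eigenspace. The fibre of $\fA$ at $D$ defines a representation containing that of Breuil and Herzig (Corollary~\ref{cor:fs}).

Theorem~\ref{thm:main} comes from a locally analytic version of Bernstein's description of smooth representations by Hecke algebras. This version needs no genericity, so it also applies to the principal series attached to semistable parameters. Let $B$ be the lower triangular Borel subgroup and $T$ the diagonal torus. Let $\mu_w$ be the algebraic part of the character inducing $\PS(w,u)$. Put $\Lambda=E[T/T_1]$, where $T_1\subseteq T$ is a compact open subgroup stable under $S_n$. In \S\ref{sec:hecke} we write down a graded algebra $\sH$, made from the smooth Hecke algebra $\End_G(\Ind_B^G\Lambda)$ and the cohomology of Bott--Samelson varieties. It is an algebra over the polynomial ring $S$ of Chern classes.

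\begin{thm}[see \S\ref{sec:loc}]\label{thm:hecke}
The thick subcategory of $\rD(G)$ generated by the representations $(\Ind_B^G\mu_w\otimes\Lambda)^\an$, $w\in S_n^d$, is equivalent to the category of perfect modules over the dg algebra $\sH\otimes_S^{\mathbf L}E$.
\end{thm}

One consequence is that $\cD$ and $\cC$ depend only on $n$, $d$ and the coefficient field (Corollary~\ref{cor:indep}).\\

Matching $\Ext$ groups is not enough to produce a functor. One must also match all Massey products, and this is the main difficulty. The proof has four steps.
\begin{enumerate}
\item Principal series are realised by sheaves on the analytic de Rham stack of $G\backslash X$, where $X$ is the flag variety.
\item The generators coming from Bott--Samelson varieties extend to the Hyodo--Kato stack of \cite{ABLRS}. The group $G$ still acts there, and the Tate twist is no longer trivial.
\item The Bruhat decomposition shows that the endomorphism algebra of these generators is pure. It is therefore formal.
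\item On the Galois side, the Hodge complexes of the same varieties define coherent sheaves on $\wh\fX$. Their endomorphism algebra is formal too, and has the same cohomology.
\end{enumerate}

Here is how this relates to earlier work. The locally analytic correspondence for $\GL_1$ is in \cite{RJRC}, and the Banach space version for $\GL_2(\qp)$ is in \cite{DEG}. For one refinement at a time, \cite[\S6.2]{EGH} and \cite{HHS} relate category $\cO$ to sheaves on local models through Bezrukavnikov's functor. The use of graded pieces of Hodge modules in that circle of ideas goes back to Bezrukavnikov and Riche \cite{BR}. Spectral sequences for the groups $\Ext^i_G$ between Orlik--Strauch representations are due to Breuil and Qian \cite{BQ}. Step (i) is a form of Beilinson--Bernstein localisation, which for admissible representations is in \cite{HPSS} and \cite{Ard}; its formulation by de Rham stacks follows Scholze's treatment of real groups \cite{Sch}. That weights force formality is a classical principle (\cite{DGMS}, \cite{BGS}; see \cite{PZ} for rigid spaces). To our knowledge the weights on locally analytic representations are new, and no fully faithful functor as in Theorem~\ref{thm:main} was known for $n\ge3$, or for $n=2$ and $L\ne\qp$.

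Our functor depends on some choices, and we do not prove that it agrees with the Taylor--Wiles patching functor. Nor do we say anything about constituents of Hecke eigenspaces outside $\cC$.

\subsection{Notation}

We write $N$ for the unipotent radical of $B$, and $W=S_n$. Let $\bG\supseteq\bB=\bT\bN$ be the $E$-groups obtained from $G\supseteq B=TN$ by restriction of scalars to $\qp$ and base change, so that $\bG=\prod_\sigma\GL_n$. Their Lie algebras are $\fg,\fb,\ft,\fn$. The Weyl group $\bW=W^d$ has longest element $w_0$ and contains $W$ diagonally. Likewise $A=\bG_m^n$ is embedded diagonally in $\bT$.

A root is \emph{positive} if it occurs in $\fn$. We let $\rho$ be the half-sum of the positive roots and put $v*\nu=v(\nu-\rho)+\rho$. The flag variety $X=\bG/\bB$ has dimension $m$, base point $x$ and Schubert cells $X_v=\bB vx$. The equivariant line bundle with fibre $\nu$ at $x$ is $\cL_\nu$. For $w\in\bW$ we set
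\[\mu_w(x_1,\dots,x_n)=\prod_{i,\sigma}\sigma(x_i)^{-h_{w_\sigma^{-1}(i),\sigma}-(n-i)},\qquad\mu=\mu_{w_0}.\]
Then $\mu-2\rho$ is dominant and $v*\mu=\mu_{vw_0}$.

For a variety $Y$, $H^*(Y)$ is de Rham cohomology and $H_*(Y)$ is its dual. We put $S=\Sym(X^*(\bT)\otimes E)$, with generators in degree $2$. It acts by Chern classes on the cohomology of any variety over $X$. Operations on sheaves are derived, and $*/H$ is the classifying stack of $H$.

\section{Preliminaries}

We prove one lemma on Bott--Samelson varieties, recall two sheaf theories, and establish a formality criterion (Proposition~\ref{prop:formal}).

\subsection{Bott--Samelson varieties}

Choose a reduced word $v=s_1\cdots s_k$ for each $v\in\bW$. Let $Z_v=\bP_{s_1}\times^\bB\dots\times^\bB\bP_{s_k}/\bB$ be the corresponding resolution of $\overline X_v$, where $\bP_s$ is the minimal parabolic subgroup attached to $s$. Put $Z=\coprod_vZ_v$, with its $\bB$-equivariant map $f:Z\to X$. For $g\in G$ let
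\[Y_g=\{(z,z')\in Z\times Z:\ gf(z)=f(z')\}.\]
If $g\in BwB$, then $Y_g$ is a translate of $Y_w$ under $\bB\times\bB$. We write $wZ$ for $Z$ equipped with the map $wf$ and the conjugated action of $w\bB w^{-1}$. Thus $Y_w=wZ\times_XZ$ carries an action of $\bB_w=\bB\cap w\bB w^{-1}$.

\begin{lm}\label{lm:BS}
Let $w\in W$.
\begin{enumerate}
\item The variety $Y_w$ has a filtration by $\bB_w$-stable closed subvarieties whose strata are affine spaces.
\item The restriction map $H^*(Z\times Z)\to H^*(Y_w)$ is surjective.
\end{enumerate}
\end{lm}
\begin{proof}
(i) Let $\gamma$ be a strictly dominant cocharacter of $A$. It has finitely many fixed points on $Z$ and on $wZ$. Its attracting cells in $X$ are the $X_y$. Since $\lim_{t\to0}\gamma(t)b\gamma(t)^{-1}\in\bT$ for $b\in\bB$, the attracting cells of $Z$ are $\bB$-stable and those of $wZ$ are $\bB_w$-stable. Each of them maps to a single $X_y$.

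A cell $C\subseteq Z$ over $X_y$ is isomorphic to $X_y\times C_y$, where $C_y$ is its fibre at $yx$, because a subgroup of $\bN$ acts simply transitively on $X_y$. The fibre $C_y$ is smooth and contracted to a point, so it is an affine space. For a cell $C'\subseteq wZ$, the fibre product $C'\times_XC$ is therefore empty or isomorphic to $C'\times C_y$. These pieces can be ordered into a filtration, since the cells of the projective variety $wZ\times Z$ can.

(ii) We first show, as in \cite{Gin}, that $H^*(Z)$ surjects onto the cohomology of $F_y=f^{-1}(yx)$. Choose a regular cocharacter of $\bT$ for which the attracting set $U$ of $yx$ is open in $X$. Both $f^{-1}(U)$ and its complement are unions of attracting cells. By parity $H^*(Z)\to H^*(f^{-1}(U))$ is surjective. The target equals $H^*(F_y)$, because $f$ is proper and $U$ is contracted to $yx$.

Now let $C'\subseteq wZ$ be a cell over $X_y$. Up to an automorphism of $C'\times Z$, the subvariety $Y_w\cap(C'\times Z)$ is $C'\times F_y$. Restriction to it is thus surjective on compactly supported cohomology. All these groups lie in even degrees, so (ii) follows by induction on the cells $C'$.
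\end{proof}

By (ii) and Poincar\'e duality we regard $H_*(Y_w)$ as a graded subspace of $H_*(Z\times Z)=\End_E(H^*(Z))$.

\subsection{De Rham and Hyodo--Kato stacks}

We view $E$-varieties, and locally profinite sets $P$ (written $\ul P$), as arc-stacks over $\pt=\operatorname{Spd}E$. The arc-stacks $\cY$ below are built from these by fibre products and quotients. The paper \cite{ABLRS} attaches to $\cY$ its analytic de Rham stack $\cY^\dR$. It also attaches to it the Hyodo--Kato stack $\cY^\HK$, which is the de Rham stack of the relative Fargues--Fontaine curve of $\cY$. For $?\in\{\dR,\HK\}$ let $\rD_?(\cY)$ be the category of solid quasi-coherent sheaves on $\cY^?$, with its six operations. We use the following results of that paper.
\begin{enumerate}
\item[(a)] The functor $(-)^\dR$ commutes with limits and colimits, and sends $\ul P$ to the space of locally constant functions on $P$. For a smooth variety $Y$, the stack $Y^\dR$ is the quotient of $Y$ by the overconvergent neighbourhood of the diagonal. For an immersion $Y'\to Y$, the product $Y'^{\,\dR}\times_{Y^\dR}Y$ is the overconvergent neighbourhood of $Y'$. See \cite[\S1.2]{ABLRS}.
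\item[(b)] Both theories satisfy excision, and proper maps are cohomologically proper. A smooth map of relative dimension $k$ is cohomologically smooth with dualising sheaf $\one(k)[2k]$, and $R\Gamma_c(\mathbb A^1,\one)=\one(-1)[-2]$. Here the Tate twist $\one(1)$ is a line bundle on $\pt^?$, trivial for $?=\dR$. See \cite[\S1.3, \S6.2, Thm.~6.3.1]{ABLRS}.
\item[(c)] Vector bundles on $\pt^\HK$ form the ordinary category of $(\varphi,N,\mathrm{Gal}_E)$-modules, and $\one(1)$ has non-zero slope. See \cite[\S6.2, \S7]{ABLRS}.
\end{enumerate}

By (a), $\cY^\dR$ is the base change of $\cY^\HK$ along $\pt^\dR\to\pt^\HK$. Pullback gives a symmetric monoidal functor
\[\real:\rD_\HK(\cY)\longrightarrow\rD_\dR(\cY),\]
which commutes with $*$-pullback and $!$-pushforward. For a closed subgroup $H\subseteq G$, the category $\rD_?(*/\ul H)$ is that of smooth representations of $H$ in $\rD_?(\pt)$, and $!$-pushforward between such stacks is compact induction (cf.\ \cite[\S5]{HM}).

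For an algebraic group $\mathbb H$ we have $\mathbb H^\dR=\mathbb H/\mathbb H^\dagger$, where $\mathbb H^\dagger$ is the germ at $1$. Pushforward from $*/\mathbb H^\dagger$ is computed by the Chevalley--Eilenberg complex (\cite{RC}, \cite{RJRC}), so it satisfies base change and the projection formula. Finally $\ul G^\dR\times_{\bG^\dR}\bG$ is the locally analytic group $G^\la$, and $\rD(G)$ is the category of quasi-coherent sheaves on $*/G^\la$ by \cite{RJRC}.

\subsection{Purity and formality}

The class of \emph{pure} objects of $\rD_\HK(\pt)$ is the smallest class that contains the $\one(-i)[-2i]$, $i\in\Z$, and is stable under direct sums and extensions. It is stable under tensor products. The functor $\real$ sends it to the usual derived category $\rD(E)$.

\begin{prop}\label{prop:formal}
On pure objects, $\real$ is isomorphic as a symmetric monoidal functor to $M\mapsto H^*(\real M)$, with zero differential.
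\end{prop}
\begin{proof}
Let $E_\infty$ be the completed cyclotomic extension of $E$. The stack $\pt^\HK$ is the quotient of the de Rham stack of the Fargues--Fontaine curve of $E_\infty$ by a profinite group acting smoothly. This curve is proper, and invariants under the group are cut out by Haar measure. By (b), $R\Gamma(\pt^\HK,-)$ therefore commutes with colimits, so the $\one(j)$ are compact.

The category $\mathcal T$ that they generate under colimits and shifts is then the symmetric monoidal category of graded modules over the graded commutative algebra
\[\mathcal N=\bigoplus_{j\in\Z}R\Gamma(\pt^\HK,\one(j)).\]
Once a basis of $\real\one(1)$ is chosen, the restriction of $\real$ to $\mathcal T$ is given by forgetting the grading and extending scalars along a morphism of commutative algebras $\epsilon:\mathcal N\to E$.

By (c) we have $H^{<0}(\mathcal N)=0$ and $H^0(\mathcal N)=\qp$. Hence $\mathcal N$ has a Sullivan model, compatible with the grading by $j$, whose generators lie in cohomological degrees $\ge1$. This model is cofibrant, so $\epsilon$ is homotopic to a strict morphism from it to $E$. There is only one strict morphism, and it kills all the generators. It respects the grading.

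It follows that $\real|_{\mathcal T}$ lifts to a symmetric monoidal functor to graded complexes of $E$-vector spaces, which puts $\one(-i)$ in grading $i$. A pure object goes to a complex whose part of grading $i$ has cohomology in degree $2i$ only. Mapping spaces between such complexes are discrete. So they form the ordinary symmetric monoidal category of evenly graded vector spaces, and the proposition follows.
\end{proof}

\section{A locally analytic Hecke algebra}\label{sec:hecke}

We define the algebra $\sH$ and identify it with the derived endomorphisms of a sheaf on the flag variety (Proposition~\ref{prop:H}).\\

Regard $\Lambda=E[T/T_1]$ as a smooth representation of $B$. Let $I$ be the space of locally constant functions $F:G\to\Lambda$ with $F(gb)=b^{-1}F(g)$, and let $\cH=\End_G(I)$.

The Bruhat decomposition filters $I|_B$. The graded pieces are $I_w=\text{c-}\!\Ind_{B_w}^B{}^w\!\Lambda$, where $w\in W$ and $B_w=B\cap wBw^{-1}$. The coinvariants $(I_w)_N$ are a twist of ${}^w\!\Lambda$ by a modulus character, so they are finitely generated and projective over $T$. Hence
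\[\cH_w:=\RHom_B(I_w,\Lambda)=\Hom_T((I_w)_N,\Lambda)\]
lies in degree $0$. It is a $\Lambda$-bimodule, free of rank one on each side. The two actions differ by the usual twisted action of $w$ on $\Lambda$. The $\cH_w$ are the graded pieces of a filtration of $\cH$.

Frobenius reciprocity and Poincar\'e duality give
\begin{equation}\label{eq:frob}
\cH\otimes\End_E(H^*(Z))=\Hom_B\big(I\otimes H^*(Z\times Z),\Lambda\big).
\end{equation}

\begin{df}
We let $\sH$ be the graded subspace of \eqref{eq:frob} formed by the maps that kill every $F\in I\otimes H^*(Z\times Z)$ such that $F(g)|_{Y_g}=0$ for all $g\in G$.
\end{df}

Put $\cY=\ul G\backslash X$. The map $\iota:\ul B\backslash Z\to\cY$ is proper, since $G/B$ is compact. For a smooth representation $V$ of $T$ we set
\[\cK(V)=\iota_*V=\bigoplus_{v\in\bW}\cK_v(V)\in\rD_\dR(\cY),\]
where $\cK_v(V)$ comes from $Z_v$. The same formula, applied to $\qp[T/T_1]$, gives a lift of $\cK(\Lambda)$ to $\rD_\HK(\cY)$.

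Let $b:\ul G\backslash\bG/\bN\to\cY$ be the natural $\bT$-torsor, and put $\cA=b_*\one$. For a $\bG_m$-torsor, (b) shows that the pushforward of $\one$ is the cone of a map $\one(-1)[-2]\to\one$, its Chern class. Using a basis of $X^*(\bT)$, we obtain in both theories a morphism of commutative algebras on $\cY$
\[\mathcal S:=\Sym\big(X^*(\bT)\otimes\one(-1)[-2]\big)\longrightarrow\one,\qquad\text{with}\quad\cA\cong\one\otimes_{\mathcal S}\one.\]
The second factor $\one$ is an $\mathcal S$-algebra through the zero map on generators. In particular $\rD_\dR(\cY)$ is $S$-linear, and there $\cA=\one\otimes_SE$.

\begin{prop}\label{prop:H}\
\begin{enumerate}
\item The space $\sH$ is a subalgebra of \eqref{eq:frob}. It contains $\Lambda$, and $S$ maps to its centre. The graded pieces of its Bruhat filtration are the $\cH_w\otimes H_*(Y_w)$.
\item There is an isomorphism of $S$-algebras $\REnd(\cK(\Lambda))\cong\sH$, compatible with the maps from $\Lambda$. Here $\sH$ has zero differential.
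\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1:} We show that the endomorphism algebra is pure.

Work in either theory, with $\qp$-coefficients in the Hyodo--Kato case. Let $\mathcal E^?\in\rD_?(\pt)$ be the enriched endomorphism algebra of $\cK(\Lambda)$. The map $\kappa:\ul B\backslash Z\to*/\ul B$ is smooth and proper. So $\kappa^*$ has a left adjoint $\kappa_\natural$, equal to $\kappa_*(k)[2k]$ on a component of dimension $k$. By adjunction
\[\mathcal E^?=\ul{\Hom}_B(J,\Lambda),\qquad J=\kappa_\natural\iota^*\iota_*\Lambda.\]
By proper base change, $J$ is, up to these twists, the cohomology with coefficients in $\Lambda$ of
\[\mathcal P=(\ul G\times^{\ul B}Z)\times_XZ.\]
This space maps to $\ul{G/B}$, with fibre $Y_g$ at $gB$. The part of it over the cell $BwB/B$ is $\ul B\times^{\ul{B_w}}Y_w$.

Apply excision to the Bruhat cells, and then to the paving of Lemma~\ref{lm:BS}(i). For an affine space $C$ of dimension $j$, the trace $R\Gamma_c(C,\one)(j)[2j]\to\one$ is an isomorphism, and it is $B_w$-equivariant. Hence $J$ is a finite successive extension of objects $I_w(i)[2i]$.

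We have $\ul\Hom_B(I_w,\Lambda)=\cH_w\otimes\one$. Indeed the computation of $\cH_w$ only uses the exact functors of $N$-coinvariants and $T_1$-invariants, which make sense with coefficients in $\rD_?(\pt)$. We conclude that $\mathcal E^\HK$ is pure. Comparing graded pieces, we also see that $\real\mathcal E^\HK\to\mathcal E^\dR$ is an isomorphism.

\emph{Step 2:} We deduce formality.

The object $\mathcal E^\HK$ is an algebra over the pure commutative algebra $\mathcal S$, and it receives a morphism from the pure algebra $\qp[T/T_1]\otimes\one$. Proposition~\ref{prop:formal} applies to this whole structure. So $\REnd(\cK(\Lambda))$ is isomorphic to its cohomology, as an $S$-algebra and compatibly with $\Lambda$.

\emph{Step 3:} We compute this cohomology.

Work in the de Rham theory. By Step 1, each $H^i(J)$ is a successive extension of copies of the $I_w$, and these are acyclic for $\Hom_B(-,\Lambda)$. Therefore
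\[\Ext^*(\cK(\Lambda),\cK(\Lambda))=\Hom_B(H^*(J),\Lambda).\]
This algebra acts on $H^*(X,\cK(\Lambda))=I\otimes H^*(Z)$. Through \eqref{eq:frob}, the action is obtained by applying $\Hom_B(-,\Lambda)$ to the restriction map
\begin{equation}\label{eq:res}
I\otimes H^*(Z\times Z)\longrightarrow H^*(J)
\end{equation}
for the closed immersion $\mathcal P\subseteq(\ul G\times^{\ul B}Z)\times Z$.

Both sides of \eqref{eq:res} are the sections of sheaves on the profinite set $G/B$. On stalks the map is $\Lambda\otimes H^*(Z\times Z)\to\Lambda\otimes H^*(Y_g)$. By Lemma~\ref{lm:BS}(ii) it is surjective, and its kernel consists of the $F$ with $F(g)|_{Y_g}=0$ for all $g$. So the action is faithful, with image $\sH$. On Bruhat graded pieces \eqref{eq:res} is $I_w\otimes H^*(Z\times Z)\to I_w\otimes H^*(Y_w)$, which gives the last assertion of (i).
\end{proof}

We write $\wt\sH=\sH\otimes_S^{\mathbf L}E$ for the Koszul dg algebra $\sH\otimes\bigwedge X^*(\bT)$, whose exterior generators have degree $1$. As $E$ is a perfect $S$-module, Proposition~\ref{prop:H} gives
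\begin{equation}\label{eq:Htilde}
\REnd_\cA(\cK(\Lambda)\otimes\cA)\cong\wt\sH.
\end{equation}

\section{Localisation}\label{sec:loc}

We pass from sheaves on $\cY$ to locally analytic representations and prove Theorem~\ref{thm:hecke}.\\

Put $\cX=G^\la\backslash X$ and consider
\[*/G^\la\xleftarrow{\ c\ }\cX\xrightarrow{\ r\ }\cY^\dR.\]
This diagram is the base change of $*/\bG\leftarrow*/\bB\to*/\bB^\dR$ along $*/\ul G^\dR\to*/\bG^\dR$. For $\nu\in X^*(\bT)$ we define
\[\Gamma_\nu:\rD_\dR(\cY)\longrightarrow\rD(G),\qquad\Gamma_\nu(\cK)=c_*(\cL_\nu\otimes r^*\cK).\]

The map $r$ factors through the $\bT^\dagger$-gerbe
\[a:\cY^\dR\times_{*/\bT^\dR}*/\bT\longrightarrow\cY^\dR,\]
so $\Gamma_\nu$ factors through $a^*$. The torsor $b$ also factors through $a$. The resulting map $a_*\one\to\cA$ is an isomorphism, because locally it is the map $\bigwedge\ft^*\to R\Gamma(\bT^\dR,\one)$ given by invariant forms. By the projection formula, $a_*$ induces isomorphisms
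\begin{equation}\label{eq:a}
\RHom(a^*\cK,a^*\cK')\cong\RHom_\cA(\cK\otimes\cA,\cK'\otimes\cA),
\end{equation}
compatible with composition.

\begin{lm}\label{lm:germs}
Let $M$ be the space of analytic germs of sections of some $\cL_\nu$ at a $\bT$-fixed point of $X$, twisted by an algebraic character of $\fb$. The complexes computing the $\fb$-homology and the $\fb$-cohomology of $M$ are homotopy equivalent to their parts of $\ft$-weight $0$. These parts are finite-dimensional, and do not change if one uses formal germs.
\end{lm}
\begin{proof}
Choose an integral element $\tau\in\ft$ with positive eigenvalues on the root coordinates at the fixed point. Each complex is the direct sum of its finite-dimensional part where $\tau=0$ and of a part on whose monomials $\tau$ acts by non-zero integers. These integers grow at most linearly with the degree, so dividing by them preserves convergence. Thus $\tau$ is invertible on the second part. The lemma follows, since every element of $\ft$ acts by a null-homotopic map.
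\end{proof}

\begin{prop}\label{prop:BB}
For all $\cK,\cK'\in\rD_\dR(\cY)$ the map
\[\RHom(a^*\cK,a^*\cK')\longrightarrow\RHom_G(\Gamma_\mu\cK,\Gamma_\mu\cK')\]
is an isomorphism.
\end{prop}
\begin{proof}
\emph{Step 1:} We reduce to finitely many fibres.

By Serre duality, $\Gamma_\mu$ has the right adjoint $\Gamma'=r_*(\cL_\mu^{-1}\otimes\omega_X[m]\otimes c^*-)$. We must show that $a_*a^*\to\Gamma'\Gamma_\mu$ is an isomorphism. Both functors are given by kernels on $(\ul G\backslash(X\times X))^\dR$. The first kernel is $\cA$, placed on the diagonal. The second is the pushforward $Q$ of $\cL_\mu\boxtimes(\cL_\mu^{-1}\otimes\omega_X)[m]$ from $G^\la\backslash(X\times X)$.

The adjunctions involved satisfy base change and the projection formula, so they hold in the $2$-category of kernels \cite[\S4]{HM}. Our transformation therefore comes from a map of kernels. This map descends to $(\bG\backslash(X\times X))^\dR$. By excision it is enough to check that it is an isomorphism at the points $(x,vx)$, $v\in\bW$.

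\emph{Step 2:} We show that $Q$ vanishes at $(x,vx)$ if $v\ne1$.

The fibre of $G^\la\backslash(X\times X)$ over this point is the quotient by $\bB^\dagger$ of the germ of $X$ at $vx$. So the fibre of $Q$ is $R\Gamma(\fb,M)[m]$, where $M$ is the space of germs of $\cL_{2\rho-\mu}$ at $vx$, twisted by $\mu$.

By Lemma~\ref{lm:germs} we may use formal germs and keep only weight $0$. Filter by the order of vanishing along the orbit $X_v$, whose conormal space is $\fn_v=\fn\cap v\fn v^{-1}$. By Shapiro's lemma, the graded pieces have cohomology
\[H^*\big(\ft\oplus\fn_v,\ \Sym^k\fn_v\otimes(2\rho+\lambda-v\lambda)\big),\qquad\lambda=\mu-2\rho.\]
Every weight in the complex computing it has the form
\[(\lambda-v\lambda)+\Big(2\rho-\sum_{\alpha\in\Psi}\alpha\Big)+(\text{a sum of positive roots}),\]
where $\Psi$ is a set of roots of $\fn_v$. Each of the three terms is a sum of positive roots, as $\lambda$ is dominant. The middle one is non-zero when $v\ne1$. So weight $0$ does not occur.

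\emph{Step 3:} We treat the point $(x,x)$.

By Step 2 both kernels are supported on the diagonal. Forget the action of $G$, and let $\delta_x$ be the skyscraper sheaf at $x$ on $X^\dR$. The map on fibres at $(x,x)$ is then $\REnd(a^*\delta_x)\to\REnd_{\bG^\dagger}(M')$, where $M'=\Ind_{\bB^\dagger}^{\bG^\dagger}\mu$ is the space of germs of $\cL_\mu$ at $x$. By Frobenius reciprocity this is the map
\[\RHom_\ft(\mu,\mu)\longrightarrow\RHom_\fb(M',\mu)\]
induced by $\fb\to\ft$ and by evaluation at $x$. The weights of $\fn$ and of the coordinates at $x$ are positive roots. So the weight $0$ part of $\bigwedge\fb\otimes M'\otimes\mu^{-1}$ is $\bigwedge\ft$, and we conclude by Lemma~\ref{lm:germs}.
\end{proof}

It remains to compare the $\Gamma_\mu\cK_v(V)$ with principal series.

\begin{lm}\label{lm:PS}
Let $V$ be a finitely generated $\Lambda$-module and $v\in\bW$. The object $\Gamma_\mu\cK_v(V)[\ell(v)]$ is a finite successive extension of one unshifted copy of $(\Ind_B^G(v*\mu)\otimes V)^\an$ and of shifts of the $(\Ind_B^G(y*\mu)\otimes V)^\an$ with $y<v$.
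\end{lm}
\begin{proof}
The base change of $*/\ul B^\dR\to\cY^\dR$ along $r$ is $*/B^\la\to\cX$. Hence, for every $\nu$,
\begin{equation}\label{eq:point}
\Gamma_\nu\cK_1(V)=(\Ind_B^G\nu\otimes V)^\an.
\end{equation}

Let $s$ be the reflection in a simple root $\alpha$. Put $\cY_s=\ul G\backslash\bG/\bP_s$, let $\pi_s:\cY\to\cY_s$ be the projection, and put $\theta_s=\pi_s^*\pi_{s*}[1]$. Suppose that $k=\langle\nu,\alpha^\vee\rangle\ge2$. We claim that for every $\cK$ there are an exact triangle and an isomorphism
\begin{equation}\label{eq:triangle}
\Gamma_\nu\theta_s\cK\longrightarrow\Gamma_{s*\nu}\cK\longrightarrow\Gamma_\nu\cK,\qquad\Gamma_{s*\nu}\theta_s\cK\cong\Gamma_\nu\theta_s\cK[1].
\end{equation}

Define $\cX_s$, $c_s$, $r_s$ as before, with $\bP_s$ in place of $\bB$. Consider the representation $F=H^0(\bP_s/\bB,\cL_{s*\nu})\cong H^1(\bP_s/\bB,\cL_\nu)$ of $\bP_s$, and put $\Phi=c_{s*}(F\otimes r_s^*-)$. Pushing forward along the $\mathbb P^1$-bundle $\cX\to\cX_s$ gives
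\[\Gamma_{s*\nu}\pi_s^*=\Phi=\Gamma_\nu\pi_s^*[1].\]
Next, $\cX\to\cY^\dR\times_{\cY_s^\dR}\cX_s$ is a base change of $*/\bB\to*/\bB\bP_s^\dagger$. It pushes $\cL_\nu$ forward to the module $M_\nu$ of germs of $\cL_\nu$ at the base point of $\bP_s/\bB$. In a coordinate $z$, the operator $(d/dz)^{k-1}$ gives the usual equivariant exact sequence
\[0\longrightarrow F\longrightarrow M_{s*\nu}\longrightarrow M_\nu\longrightarrow0.\]
Tensor it with the pullback of $\cK$ and push forward to $*/G^\la$. By proper base change the first term becomes $\Phi\pi_{s*}\cK$. The other two become $\Gamma_{s*\nu}\cK$ and $\Gamma_\nu\cK$. This proves \eqref{eq:triangle}.

If $v=s_1\cdots s_l$ is the chosen word, then $\cK_v(V)[l]=\theta_{s_l}\cdots\theta_{s_1}\cK_1(V)$. Since $\mu-\rho$ is regular, for each $\nu\in\bW*\mu$ either $\nu$ or $s*\nu$ satisfies the hypothesis of \eqref{eq:triangle}. Applying \eqref{eq:triangle} $l$ times and then \eqref{eq:point}, we obtain one shifted principal series for each subword. The full word gives $v*\mu$. It is unshifted, because $\langle s_{j+1}\cdots s_l*\mu,\alpha_j^\vee\rangle\ge2$ for all $j$, the word being reduced.
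\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hecke}]
By \eqref{eq:Htilde}, \eqref{eq:a} and Proposition~\ref{prop:BB} we have $\REnd_G(\Gamma_\mu\cK(\Lambda))\cong\wt\sH$. So $\Perf(\wt\sH)$ is equivalent to the thick subcategory generated by $\Gamma_\mu\cK(\Lambda)$. By Lemma~\ref{lm:PS} and induction on $v$, this is the category in the statement.
\end{proof}

The ring $\Lambda$ is regular, and the equivalence is compatible with its action. So for a finitely generated $\Lambda$-module $V$, the object $\Gamma_\mu\cK(V)$ corresponds to $V\otimes_\Lambda^{\mathbf L}\wt\sH$.

\begin{rk}
Up to this point nothing is special to $\GL_n$. Theorem~\ref{thm:hecke} holds, with the same proof, for any split connected reductive group over $L$ and any $\mu$ with $\mu-2\rho$ dominant.
\end{rk}

\section{The generic crystabelline case}

We describe $\cD$ by a finite-dimensional algebra (Proposition~\ref{prop:block}), find the same algebra on $\wh\fX$ (Proposition~\ref{prop:hodge}), and prove Theorem~\ref{thm:main}.

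\subsection{The finite slope block}\label{sec:block}

For $u\in W$ and $w\in\bW$ put
\[\xi_u(x_1,\dots,x_n)=\prod_i\chi_{u^{-1}(i)}(x_i)\,|x_i|_L^{-(n-i)},\qquad\PS(w,u)=(\Ind_B^G\mu_w\xi_u)^\an.\]
By \cite[\S5.1]{BH}, the constituents of $\PS(w,u)$ are the $C(\tau,u)$ with $\tau\ge w$. For fixed $u$ they are pairwise non-isomorphic, and the socle $C(w,u)$ occurs once.

A non-zero map between two of the $C(w,u)$ is an isomorphism. It follows that $\cC$ is stable under kernels, cokernels and extensions, and that these are its simple objects. So $\cD$ is the thick subcategory generated by the $\PS(w,u)$. By Lemma~\ref{lm:PS} it is also generated by the $\Gamma_\mu\cK(\xi_u)$. We choose $T_1$ in the kernel of all the $\xi_u$.

Consider the graded subspace
\[\sE=\bigoplus_{u,u'\in W}H_*(Y_{u'u^{-1}})\ \subseteq\ \End_E\Big(\bigoplus_{u\in W}H^*(Z)\Big),\]
where the summand $(u,u')$ maps the copy $u$ to the copy $u'$. Write $E[[t]]=E[[t_1,\dots,t_n]]$.

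\begin{prop}\label{prop:block}
The space $\sE$ is an $S$-algebra. Put $\wt\sE=\sE\otimes_S^{\mathbf L}E$. Then $\cD$ is equivalent to the thick subcategory of $\Perf(\wt\sE\otimes E[[t]])$ generated by $\wt\sE$, on which the $t_i$ act by $0$. The object $\Gamma_\mu\cK_v(\xi_u)$ corresponds to the summand of $\wt\sE$ cut out by $H^*(Z_v)$ in the copy $u$.
\end{prop}
\begin{proof}
Let $\fZ\subseteq\Lambda$ be the invariants of the twisted action of $W$. It is central in $\cH$, and $I$ is a finitely generated projective representation (see \cite{Ren}). By \eqref{eq:generic} the $\xi_u$ form a free orbit, with $w\cdot\xi_u=\xi_{wu}$. They define a maximal ideal $\mathfrak m$ of $\fZ$. Denote $\mathfrak m$-adic completions by a hat. Then $\wh\fZ\cong E[[t]]$ and $\wh\Lambda=\prod_u\wh\fZ\,1_u$, for idempotents $1_u$.

The module $1_{u'}\wh\cH_w1_u$ vanishes unless $w=u'u^{-1}$, in which case it is free of rank one over $\wh\fZ$. So $1_{u'}\wh\cH1_u$ is free of rank one, and Proposition~\ref{prop:H}(i) gives
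\[1_{u'}\wh\sH1_u=1_{u'}\wh\cH1_u\otimes H_*(Y_{u'u^{-1}}).\]

By projectivity, $\cH/\mathfrak m\cH$ is the endomorphism algebra of the sum of the smooth inductions of the $\xi_u$. By \eqref{eq:generic} these inductions are absolutely irreducible and isomorphic to each other. Hence generators of the modules $1_u\wh\cH1_1$ are invertible, and they identify $\wh\cH$ with the algebra of $W\times W$ matrices over $\wh\fZ$. Under this identification $\wh\sH=\sE\otimes\wh\fZ$. In particular $\sE$ is an $S$-algebra.

By Theorem~\ref{thm:hecke}, $\cD$ is generated inside $\Perf(\wt\sH)$ by the modules $\xi_u\otimes_\Lambda^{\mathbf L}\wt\sH$. The $\Ext$ groups between them are $\mathfrak m$-power torsion, so the flat base change $-\otimes_\fZ\wh\fZ$ is fully faithful on $\cD$. It takes $\xi_u\otimes_\Lambda^{\mathbf L}\wt\sH$ to $1_u\wt\sE$.
\end{proof}

We now locate the simple objects. Cycle classes give $\sE$ a $\Q$-structure. By \cite[\S8.6]{CG}, this is the $\Ext$ algebra of the complex $\bigoplus_u(u^{-1}f)_*\Q$ on the complex flag variety, acting on hypercohomology. By the decomposition theorem, the pushforward of $\Q[\ell(v)]$ from $Z_v$ is the sum of $\IC_v$ and of shifts of the $\IC_y$ with $y<v$. Let $e_{v,u}\in\sE^0$ be an idempotent cutting out $\IC_v$ in the copy $u$.

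\begin{prop}\label{prop:simple}
Under the equivalence of Proposition~\ref{prop:block}, $C(vw_0,u)$ corresponds to $e_{v,u}\wt\sE[\ell(v)]$.
\end{prop}
\begin{proof}
Let $C'_{v,u}\in\cD$ correspond to $e_{v,u}\wt\sE[\ell(v)]$. We have
\begin{equation}\label{eq:ext}
\RHom_G(C'_{v,u},C'_{v',u'})=\Big(\Ext^*_X(u^{-1}\IC_v,u'^{-1}\IC_{v'})\otimes_S^{\mathbf L}E\Big)\otimes\bigwedge(E^n[-1]).
\end{equation}
The Koszul generators have degree $1$. So for $u=u'$ and $v\ne v'$ this complex lies in degrees $>0$.

Fix $u$, write $C_y=C(yw_0,u)$ and $C'=C'_{v,u}$, and assume that $C'_{y,u}\cong C_y$ for $y<v$. The object $\Gamma_\mu\cK_v(\xi_u)[\ell(v)]$ is the sum of $C'$ and of shifts of such $C_y$. By Lemma~\ref{lm:PS}, the cohomology of $C'$ contains $C_v$ exactly once, in degree $0$. Its other constituents are among the $C_y$ with $y<v$.

If the top cohomology of $C'$ were in a degree $i>0$, there would be a non-zero map $C'\to C_y[-i]$, contradicting \eqref{eq:ext}. Dually there is no cohomology in negative degrees. So $C'\in\cC$. By \eqref{eq:ext} again, no $C_y$ with $y<v$ is a subobject or a quotient of $C'$. Hence $C'\cong C_v$.
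\end{proof}

\begin{coroll}\label{cor:indep}
Up to an equivalence respecting the labels $(w,u)$, the categories $\cD$ and $\cC$ depend only on $n$, $d$ and $E$. The $\Ext$ groups between their simple objects are given by \eqref{eq:ext}.
\end{coroll}

\subsection{The stack of $(\varphi,\Gamma)$-modules}

Let $\wt\fg=\bG\times^\bB\fb$ be the Grothendieck--Springer resolution. It is a vector bundle over $X$. For any vector bundle $\mathcal V$ over $X$, let $\mathcal V^\wedge$ be its completion along the zero section.

\begin{lm}\label{lm:model}
There is an isomorphism
\[\wh\fX\cong[\wt\fg^\wedge/A]\times\Spf E[[t]]\]
identifying $\fX^\crs$ with $[X/A]$. For $D\in\fX^\crs(E)$, we have $C(vw_0,u)\in\Cs(D)$ if and only if $D$ lies in $u^{-1}\overline X_v$.
\end{lm}
\begin{proof}
Let $\Delta=\bigoplus_i\mathcal R(\chi_i)$, a $(\varphi,\Gamma)$-module of weights $0$. Let $\wh\fX_\Delta$ be the completion of the stack of $(\varphi,\Gamma)$-modules along $*/\mathrm{Aut}(\Delta)=*/A$. Fontaine's functor $D_{\mathrm{pdR}}$, with its nilpotent operator, maps $\wh\fX_\Delta$ to $[\fg/\bG]$. By \cite[Prop.~3.12]{Wu}, a point of $\wh\fX$ is the same as a point of $\wh\fX_\Delta$ together with a flag stable under this operator. On $\fX^\crs$ the flag is the Hodge filtration. So we have to identify $\wh\fX_\Delta$ with $[\wh\fg/A]\times\Spf E[[t]]$ over $[\fg/\bG]$, where $\wh\fg$ is the completion at $0$.

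By \eqref{eq:generic} and \cite{KPX} we have $H^0(\End\Delta)=E^n$ and $H^2(\End\Delta)=0$. The space $U=H^1(\End\Delta)$ has dimension $n+dn^2$. Since $A$ is linearly reductive, the universal first-order deformation extends order by order to an $A$-equivariant deformation over the completion $\wh U$. The map $[\wh U/A]\to\wh\fX_\Delta$ is an isomorphism on reduced stacks and on deformation complexes. Hence it is an isomorphism.

The bundle $D_{\mathrm{pdR}}$ on $\wh U$ can be trivialised $A$-equivariantly, starting from a basis adapted to the $\chi_i$. Its operator becomes an equivariant map $\wh U\to\wh\fg$. The kernel of the differential is the space $H^1_g(\End\Delta)$ of de Rham deformations. By \eqref{eq:generic} and the Bloch--Kato dimension formulas (see \cite{Nak}), this kernel has dimension $n$. It consists of the unramified deformations of the $\chi_i$, so $A$ acts trivially on it. The differential is therefore surjective. Adding $n$ invariant coordinates $t_i$ gives $\wh U\cong\wh\fg\times\Spf E[[t]]$.

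It remains to match conventions. In \cite[\S5.1]{BH} flags are points of $\bG/\overline\bB$, with $\overline\bB$ upper triangular. The refinement $u$ is the flag $u^{-1}\overline\bB$. One has $C(w,u)\in\Cs(D)$ exactly when the Hodge filtration is in relative position $\le ww_0$ with respect to it. The involution $g\mapsto{}^tg^{-1}$ exchanges $\overline\bB$ and $\bB$, fixes $\bW$ and preserves $A$. Applying it gives the statement.
\end{proof}

Through Lemma~\ref{lm:model} and GAGA for $X$, we view $\Dc(\wh\fX)$ as the category of $A$-equivariant coherent complexes on the formal scheme $\wt\fg^\wedge\times\Spf E[[t]]$.

\subsection{Hodge complexes}

We recall Koszul duality for an $A$-equivariant vector bundle $\mathcal V$ on $X$. The functor $R\mathcal Hom(\cO_X,-)$ identifies $\Dc([\mathcal V^\wedge/A])$ with the equivariant dg modules over $\Sym(\mathcal V[-1])$ that are perfect over $\cO_X$. Pushforward from a subbundle corresponds to extension of scalars.

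For a smooth variety $Y$ put $\Omega_Y=\bigoplus_k\Omega^k_Y[-k]$, with zero differential. The algebra attached to $T^*X$ is $\Omega_X$. The trace form gives an exact sequence
\[0\longrightarrow T^*X\longrightarrow\wt\fg\longrightarrow\ft^*\otimes\cO_X\longrightarrow0.\]
It is the dual Atiyah sequence of $\bG/\bN\to X$, so its class is given by the Chern classes in $H^1(X,\Omega^1_X)$. The algebra attached to $\wt\fg$ is therefore $\Omega_X\otimes_S^{\mathbf L}E$.

Consider the $A$-equivariant $\Omega_X$-module
\[\cM=\bigoplus_{u\in W}(u^{-1}f)_*\Omega_Z.\]

\begin{prop}\label{prop:hodge}
There is an isomorphism of $S$-algebras $\REnd^A_{\Omega_X}(\cM)\cong\sE$.
\end{prop}
\begin{proof}
\emph{Step 1:} We express the morphisms in terms of Hodge cohomology.

Translating by $u'$, we may consider morphisms from $(wf)_*\Omega_Z$ to $f_*\Omega_Z$, with $w=u'u^{-1}$. Let $\mathbf Y$ be the derived fibre product $wZ\times_XZ$, and put $\Omega_{\mathbf Y}=\Sym(\mathbb L_{\mathbf Y}[-1])$. This construction takes fibre products to tensor products. On a component of $Z$ of dimension $k$ we have $\Omega_Z=\mathcal Hom_\cO(\Omega_Z,\omega_Z[-k])$. So adjunction and Serre duality give, on that component,
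\begin{equation}\label{eq:serre}
\RHom_{\Omega_X}((wf)_*\Omega_Z,f_*\Omega_Z)=R\Gamma(\mathbf Y,\Omega_{\mathbf Y})^*[-2k].
\end{equation}
Equivariant morphisms are dual to the $A$-invariants on the right. Their action on Hodge cohomology is dual to the restriction map from $Z\times Z$ to $\mathbf Y$.

\emph{Step 2:} We replace $\mathbf Y$ by a smooth variety.

Let $\bV$ be the unipotent group whose roots occur in neither $\bB$ nor $w\bB w^{-1}$. Let $\gamma$ be a strictly antidominant cocharacter of $A$; it contracts $\bV$ to $1$. Put
\[\wt Y=\{(g,z,z')\in\bV\times Z\times Z:\ gwf(z)=f(z')\}.\]
It is projective over $\bV$. The equation is transversal where $g=1$, because $\operatorname{Lie}\bV+w\fb w^{-1}+\fb=\fg$. The locus where it is not transversal is closed, $\gamma$-stable and proper over $\bV$, so it is empty. Thus $\wt Y$ is smooth, and $\mathbf Y$ is its derived fibre at $1$. Hence
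\begin{equation}\label{eq:fibre}
R\Gamma(\mathbf Y,\Omega_{\mathbf Y})=R\Gamma(\wt Y,\Omega_{\wt Y})\otimes^{\mathbf L}_{\Gamma(\bV,\Omega_\bV)}E.
\end{equation}

\emph{Step 3:} We compute the part of weight $0$.

The variety $\wt Y$ is paved by the attracting cells of its finitely many $\gamma$-fixed points. Let $C$ be a cell of codimension $j$. Let $T^+$ and $T^-$ be its tangent and normal spaces at the fixed point; their $\gamma$-weights are positive and negative respectively. The local cohomology of $\Omega^k_{\wt Y}$ along $C$ lies in degree $j$, and has the same character as
\[\Sym(T^{+*})\otimes\Sym(T^-)\otimes\det T^-\otimes\textstyle\bigwedge^k(T^{+*}\oplus T^{-*}).\]
All its $\gamma$-weights are $\le0$. Weight $0$ occurs only for $k=j$, on a line where $A$ acts trivially.

So $R\Gamma(\wt Y,\Omega^k_{\wt Y})$ has $\gamma$-weights $\le0$. Its part of weight $0$ equals its $A$-invariants and lies in degree $k$. The augmentation ideal of $\Gamma(\bV,\Omega_\bV)$ has weights $<0$. By \eqref{eq:fibre}, $R\Gamma(\mathbf Y,\Omega_{\mathbf Y})$ also has weights $\le0$, and has the same part of weight $0$.

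The cocharacter $\gamma$ acts trivially on de Rham cohomology. So the Hodge--de Rham spectral sequence, taken in weight $0$, identifies $H^k(\wt Y,\Omega^k_{\wt Y})^A$ with $H^{2k}(\wt Y)$. By contraction this is $H^{2k}(Y_w)$. Both identifications are compatible with restriction from $Z\times Z$. With Lemma~\ref{lm:BS}(ii), it follows that the cohomology of $\REnd^A_{\Omega_X}(\cM)$ acts faithfully on $\bigoplus_uH^*(Z)$, with image $\sE$.

\emph{Step 4:} We prove formality.

The algebra $\Omega_X$, the module $\cM$ and the action of $S$ are all graded by the degree of forms. By Step 3 and \eqref{eq:serre}, the endomorphisms of grading $i$ have cohomology in degree $2i$ only, and only finitely many $i$ occur. As at the end of the proof of Proposition~\ref{prop:formal}, such an $S$-algebra is isomorphic to its cohomology.
\end{proof}

\subsection{The functor}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
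\emph{Step 1:} We construct $\fA$.

Let $\cG=\bigoplus_{v,u}\cG_{v,u}$ be the complex on $[(T^*X)^\wedge/A]$ that is Koszul dual to $\cM$. Let $i:T^*X\to\wt\fg$ be the inclusion. Then $i_*\cG$ is Koszul dual to $\cM\otimes_S^{\mathbf L}E$. By Proposition~\ref{prop:hodge} its endomorphism algebra is $\wt\sE$. So the object
\[i_*\cG[-m]\boxtimes\cO_{\Spf E[[t]]}\in\Dc(\wh\fX)\]
has endomorphism algebra $\wt\sE\otimes E[[t]]$. It defines a fully faithful functor from $\Perf(\wt\sE\otimes E[[t]])$ to $\Dc(\wh\fX)$. We let $\fA$ be its composite with the embedding of Proposition~\ref{prop:block}.

By Proposition~\ref{prop:simple}, $\fA(C(vw_0,u))$ is the pushforward, at $t=0$, of
\[\cG'_{v,u}:=e_{v,u}\,\cG_{v,u}[\ell(v)-m].\]
This is the translate of $\cG'_{v,1}$ by $u^{-1}$. We now take $u=1$ and drop it from the notation.

\emph{Step 2:} We find the support.

The complex $\cG_v$ is supported over $\overline X_v$. It is non-zero at every point of $X_v$, since $Z_v\to\overline X_v$ is an isomorphism there. The complement $(1-e_v)\cG_v$ is a sum of shifts of the $\cG'_y$ with $y<v$, because the corresponding relation holds between the idempotents of $\sE$. So the support of $\cG'_v$ in $X$ is exactly $\overline X_v$. With Lemma~\ref{lm:model} this proves (iii).

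\emph{Step 3:} We show that $\cG'_v$ is a Cohen--Macaulay sheaf of dimension $m$.

For this we may forget the action of $A$. The Koszul dual of the graded module of a filtered $D$-module is its graded de Rham complex, and the latter commutes with proper direct images \cite{Lau}. So $\cG_v[\ell(v)-m]$ is the completion of the graded module of the filtered direct image of $\cO_{Z_v}$.

By Saito's decomposition theorem \cite[Thm.~5.3.1]{Sai}, this direct image is the sum of the Hodge module $\IC_v$ and of shifts of Hodge modules supported on $\overline X_v\setminus X_v$. The graded module of a Hodge module is Cohen--Macaulay of dimension $m$ \cite[Lem.~5.1.13]{Sai}. Thus
\[\cG_v[\ell(v)-m]=\mathcal I_v\oplus\mathcal J_v,\]
where $\mathcal I_v$ is a Cohen--Macaulay sheaf of dimension $m$ and $\mathcal J_v$ vanishes over $X_v$.

By \eqref{eq:serre} and Step 3 of the proof of Proposition~\ref{prop:hodge}, the ring of all endomorphisms of $\cG'_v$ is the product of its $\gamma$-weight spaces. These weights are $\ge0$, and the part of weight $0$ is $e_v\sE^0e_v=E$. So this ring is local.

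The identity of $\cG'_v$ is the sum of two maps, which factor through $\mathcal I_v$ and $\mathcal J_v$ respectively. One of them is invertible. By Step 2 it is not the second. Hence $\cG'_v$ is a direct summand of $\mathcal I_v$, as required.

Cohen--Macaulay sheaves of a given dimension are stable under extensions, which proves (i). For $v=w_0$ the sheaf $\mathcal I_v$ is the structure sheaf of the zero section, which proves (ii).
\end{proof}

We end by recovering the representation of Breuil and Herzig. For $D\in\fX^\crs(E)$, the construction of \cite[\S5.1]{BH} gives $\Pi(D)^{\mathrm{fs}}=\bigoplus_{C\in\Cs(D)}\Pi(D)^{\mathrm{fs}}_C$. The summand indexed by $C$ has socle $C$, and no constituent of $\Pi(D)^{\mathrm{fs}}_C/C$ lies in $\Cs(D)$.

\begin{coroll}\label{cor:fs}
For each $D\in\fX^\crs(E)$ there is an ind-object $\Pi(D)$ of $\cC$ such that, functorially in $\pi\in\cC$,
\[\Hom_G(\pi,\Pi(D))=\big(\fA(\pi)\otimes k(D)\big)^*.\]
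Its irreducible subrepresentations are exactly the members of $\Cs(D)$, and it contains $\Pi(D)^{\mathrm{fs}}$.
\end{coroll}
\begin{proof}
By Theorem~\ref{thm:main}(i) the right-hand side is left exact in $\pi$, so it is ind-representable. The description of the socle is Theorem~\ref{thm:main}(iii). By the same two statements, $\fA(C)\to\fA(\Pi(D)^{\mathrm{fs}}_C)$ is an isomorphism near $D$. So every embedding $C\to\Pi(D)$ extends uniquely to $\Pi(D)^{\mathrm{fs}}_C$. The sum of these extensions is injective on the socle, hence injective.
\end{proof}

\begin{thebibliography}{ABLRS}

\bibitem[ABLRS]{ABLRS} J.~Ansch\"utz, G.~Bosco, A.-C.~Le Bras, J.~E.~Rodr\'iguez Camargo and P.~Scholze. Analytic de Rham stacks of Fargues--Fontaine curves. arXiv:2510.15196.

\bibitem[Ard]{Ard} K.~Ardakov. Equivariant $\mathcal D$-modules on rigid analytic spaces. \emph{Ast\'erisque}, 423, 2021.

\bibitem[BGS]{BGS} A.~Beilinson, V.~Ginzburg and W.~Soergel. Koszul duality patterns in representation theory. \emph{J. Amer. Math. Soc.}, 9, 1996.

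\bibitem[BR]{BR} R.~Bezrukavnikov and S.~Riche. Affine braid group actions on derived categories of Springer resolutions. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 45, 2012.

\bibitem[BD]{BD} C.~Breuil and Y.~Ding. Hodge filtration and crystalline representations of $\GL_n$. arXiv:2512.12153.

\bibitem[BHS]{BHS} C.~Breuil, E.~Hellmann and B.~Schraen. A local model for the trianguline variety and applications. \emph{Publ. Math. IH\'ES}, 130, 2019. (Numbering as quoted in \cite{BH}.)

\bibitem[BH]{BH} C.~Breuil and F.~Herzig. Towards the finite slope part for $\GL_n$. \emph{Int. Math. Res. Not.}, 2020.

\bibitem[BQ]{BQ} C.~Breuil and Z.~Qian. Splitting and making explicit the de Rham complex of the Drinfeld space. arXiv:2407.06651.

\bibitem[CG]{CG} N.~Chriss and V.~Ginzburg. \emph{Representation theory and complex geometry}. Birkh\"auser, 1997.

\bibitem[DGMS]{DGMS} P.~Deligne, P.~Griffiths, J.~Morgan and D.~Sullivan. Real homotopy theory of K\"ahler manifolds. \emph{Invent. Math.}, 29, 1975.

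\bibitem[Din]{Ding} Y.~Ding. $p$-adic Hodge parameters in the crystabelline representations of $\GL_n$. \emph{Publ. Math. IH\'ES}, 2025.

\bibitem[DEG]{DEG} A.~Dotto, M.~Emerton and T.~Gee. A categorical $p$-adic Langlands correspondence for $\GL_2(\qp)$. arXiv:2603.26887.

\bibitem[EGH]{EGH} M.~Emerton, T.~Gee and E.~Hellmann. An introduction to the categorical $p$-adic Langlands program. arXiv:2210.01404.

\bibitem[Gin]{Gin} V.~Ginzburg. Perverse sheaves and $\mathbb C^*$-actions. \emph{J. Amer. Math. Soc.}, 4, 1991.

\bibitem[HHS]{HHS} E.~Hellmann, V.~Hernandez and B.~Schraen. Patching and multiplicities of $p$-adic eigenforms. Preprint, 2024.

\bibitem[HM]{HM} C.~Heyer and L.~Mann. $6$-functor formalisms and smooth representations. Preprint, 2024.

\bibitem[HPSS]{HPSS} C.~Huyghe, D.~Patel, T.~Schmidt and M.~Strauch. $\mathcal D^\dagger$-affinity of formal models of flag varieties. \emph{Math. Res. Lett.}, 26, 2019.

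\bibitem[KPX]{KPX} K.~Kedlaya, J.~Pottharst and L.~Xiao. Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules. \emph{J. Amer. Math. Soc.}, 27, 2014.

\bibitem[Lau]{Lau} G.~Laumon. Sur la cat\'egorie d\'eriv\'ee des $\mathcal D$-modules filtr\'es. In \emph{Lecture Notes in Math.}, 1016. Springer, 1983.

\bibitem[Nak]{Nak} K.~Nakamura. Classification of two-dimensional split trianguline representations of $p$-adic fields. \emph{Compos. Math.}, 145, 2009.

\bibitem[PZ]{PZ} A.~Petrov and B.~Zavyalov. Formality for rigid-analytic spaces satisfying the weight-monodromy conjecture. arXiv:2607.14517.

\bibitem[Ren]{Ren} D.~Renard. \emph{Repr\'esentations des groupes r\'eductifs $p$-adiques}. Soc. Math. France, 2010.

\bibitem[RJRC]{RJRC} J.~Rodrigues Jacinto and J.~E.~Rodr\'iguez Camargo. Solid locally analytic representations. arXiv:2305.03162.

\bibitem[RC]{RC} J.~E.~Rodr\'iguez Camargo. The analytic de Rham stack in rigid geometry. arXiv:2401.07738.

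\bibitem[Sai]{Sai} M.~Saito. Modules de Hodge polarisables. \emph{Publ. Res. Inst. Math. Sci.}, 24, 1988.

\bibitem[Sch]{Sch} P.~Scholze. Geometrization of the real local Langlands correspondence. Lecture notes, 2024.

\bibitem[Wu]{Wu} Z.~Wu. Geometric translations of $(\varphi,\Gamma)$-modules for $\GL_2(\qp)$. arXiv:2405.16637.

\end{thebibliography}

\end{document}
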